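\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Admissibility of rank tests and rank estimators under a shift model with unknown error density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider independent observations whose distributions differ only by a shift, the common error density being unknown. Rank procedures are the standard tools in this setting. Adaptive procedures dominate them asymptotically, so one may suspect that they can also be dominated in large finite samples. In this paper, we show that they cannot. The nonrandomized one-sided Wilcoxon, normal scores, van der Waerden and log-rank tests are admissible among all tests at every sample size, although only shift alternatives are allowed. The same holds for their regression versions, and for the Wilcoxon and normal scores signed-rank tests under symmetry. In fact, any other test of the same exact size has strictly smaller local power at some finite mixture of normal densities. It follows that the Hodges--Lehmann estimators cannot be improved in both tails when the medians defining them are unique. The proof uses a prior under which the log density is built from L\'evy processes. For every operator monotone score function, such a prior makes Jaeckel's rank dispersion the negative log marginal likelihood.
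\end{abstract}

\section{Introduction}

In many comparative studies, a treatment is assumed to shift the distribution of the response, while nothing is known about the shape of that distribution. Rank tests are widely used for such data. Their size is exact, and their efficiency is high. Relative to the $t$-test, the Pitman efficiency of the Wilcoxon test is at least $0.864$ (Hodges and Lehmann, 1956), and that of the normal scores test is at least $1$ (Chernoff and Savage, 1958).

Their classical finite-sample justification is much weaker. Each is locally most powerful \emph{among rank tests} for a suitable density (H\'ajek and \v{S}id\'ak, 1967). This leaves open whether a test that uses the numerical values of the observations can be at least as powerful for every density and more powerful for some. The question of the admissibility of the Wilcoxon test is associated with Lehmann; see Lehmann and Romano (2005, Chapter 6) and Lehmann (2009) for background. The goal of this paper is to settle it in the pure shift model, and to do the same for the signed-rank test and the related estimators.

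We construct a prior on the error density under which the rank test is locally Bayes. Earlier links between rank methods and nonparametric Bayes methods mostly use the Dirichlet process. Ferguson (1973) obtained the Mann--Whitney statistic as a limit of Bayes estimators of $P(X\le Y)$, and Diaconis and Freedman (1986) studied location posteriors with atoms at the pairwise averages. These priors select discrete distributions, and they do not give admissibility in a model of densities.

For the Wilcoxon test, our prior is a reweighted logistic Gaussian process prior (Leonard, 1978; Lenk, 1988). It rests on a formula for the mixed moments of exponential Brownian motion that is familiar from the replica theory of directed polymers (Kardar, 1987; Parisi, 1990). For other scores, we add jumps. Processes with independent increments have long been used to model the log survival function (Doksum, 1974). Here they model the log density, and this choice makes the log marginal likelihood linear in the order statistics.

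Section~\ref{sec:motive} explains why the shift model is the difficult case. Section~\ref{sec:model} introduces the models and a condition on the scores. Section~\ref{sec:main} constructs the prior and proves the main results. Section~\ref{sec:scores} verifies the condition for the classical scores. An appendix supplies the property of the normal quantile function that we need.

\section{Motivating problem}\label{sec:motive}

Suppose a control sample has density $f(y)$ and a treated sample has density $f(y-\theta)$. We wish to test $\theta=0$ against $\theta>0$. If $f$ has finite Fisher information, not knowing $f$ costs nothing asymptotically (Stein, 1956). There are tests and estimators that estimate $-f'/f$ and are asymptotically efficient for all such $f$ at once (H\'ajek, 1962; Beran, 1974; Stone, 1975). In the limit, they match the Wilcoxon procedures at logistic densities and beat them at the others.

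It is therefore plausible that a carefully tuned adaptive test dominates the Wilcoxon test once the samples are large enough. The usual argument for admissibility does not exclude this. For a single smooth $f$, the locally best test of exact size is the permutation test based on the values of $-f'/f$ at the observations; compare Lehmann and Stein (1949). In general this is not a rank test, even when $f$ is logistic.

The narrowness of the model adds to the difficulty. The fewer alternatives there are, the fewer inequalities a competitor must satisfy. Moreover, the shift model is not preserved by general monotone transformations, so invariance gives no reason to use ranks. We will show that a competitor that is no worse against small shifts must equal the rank test almost everywhere. Admissibility against any wider class of alternatives with densities then follows.

\section{Shift models and their rank statistics}\label{sec:model}

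\subsection{Shift models}

Let $N\ge2$, and let $c=(c_1,\ldots,c_N)$ be a known nonzero vector. We observe
\[
Y_i=\theta c_i+e_i,\qquad i=1,\ldots,N,
\]
where the $e_i$ are independent with a common unknown density $f$. We consider two models.
\begin{description}
\item[Model A.] The density $f$ is arbitrary. The choice $c_i\in\{0,1\}$ gives the two-sample problem, and a general $c$ gives simple regression.
\item[Model B.] The density $f$ is symmetric about $0$. The choice $c_i=1$ gives the one-sample and matched-pairs problems.
\end{description}

A test is a measurable function $\psi:\R^N\to[0,1]$, and its power is $\beta_\psi(\theta,f)=E_{\theta,f}\,\psi(Y)$. Let $\cF_0$ be the class of densities of $G*N(0,\sigma^2)$, where $\sigma>0$ and $G$ is a distribution with finite support. In Model B we require $G$ to be symmetric about $0$. These densities are smooth and positive, and they have finite Fisher information. For $f\in\cF_0$, the power of every test is differentiable in $\theta$. We write $\dot\beta_\psi(f)$ for its derivative at $\theta=0$.

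\subsection{Scores and statistics}

Let $a_1,\ldots,a_N$ be scores with mean $\bar a$. We assume the following properties.
\begin{enumerate}
\item In Model A, $\bar a=0$. In Model B, $a_1\ge0$.
\item There is a nonnegative measure $\nu$ on $(0,\infty)$ such that
\begin{equation}\label{moment}
a_{j+1}-a_j=\int_0^\infty r^j\,\nu(dr),\qquad j=1,\ldots,N-1.
\end{equation}
\end{enumerate}
In Model A, the first property is only a normalization, since centering the scores changes the statistic below by a constant. The second implies that the scores are nondecreasing.

We may take $\nu$ to have finite support. Indeed, if $\nu\neq0$, the vector of increments in \eqref{moment} is a positive multiple of the mean of $(1,r,\ldots,r^{N-2})$ under the probability measure proportional to $r\,\nu(dr)$. The mean of an integrable random vector in a Euclidean space is a convex combination of finitely many of its values.

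For $y\in\R^N$, let $y_{(j)}$ and $|y|_{(j)}$ be the increasingly ordered coordinates and absolute coordinates. Let $R_i$ and $R_i^+$ be the ranks of $y_i$ and $|y_i|$. Define
\[
\begin{array}{lll}
\text{Model A:}& D(y)=\sum_j a_j\,y_{(j)},& T(y)=\sum_i c_i\,a_{R_i};\\[1ex]
\text{Model B:}& D(y)=\sum_j a_j\,|y|_{(j)},& T(y)=\sum_i c_i\sgn(y_i)\,a_{R_i^+}.
\end{array}
\]
The function $D$ is the dispersion of Jaeckel (1972), or its signed version. By the rearrangement inequality, $D$ is a maximum of finitely many linear functions whose average is zero. Hence it is convex, Lipschitz and nonnegative. Outside a finite union of hyperplanes,
\begin{equation}\label{grad}
T=c\cdot\nabla D .
\end{equation}

A one-sided nonrandomized rank test has the form
\begin{equation}\label{test}
\varphi(y)=\ind\{T(y)>t\}.
\end{equation}
Its size $\alpha=\beta_\varphi(0,f)$ does not depend on $f$. This follows from the invariance of the null distribution under permutations and, in Model B, under changes of sign.

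\section{Admissibility of rank procedures}\label{sec:main}

Let $w_0\ge0$ be the mass of $\nu$ at $1$, and let $w_1,\ldots,w_L$ be its masses at the other support points $r_1,\ldots,r_L$. Put $\lambda_\ell=w_\ell r_\ell/(r_\ell-1)^2$ and
\begin{equation}\label{kappa}
\kappa(s)=\gamma s+\frac{w_0}{2}s^2+\sum_{\ell=1}^L\lambda_\ell(r_\ell^s-1),
\end{equation}
where $\gamma$ is chosen so that $\kappa(N)=0$. Given $\varepsilon>0$, we generate a random density as follows.

\begin{description}
\item[Step I.] Let $B^-$ and $B^+$ be standard Brownian motions. Let $P_\ell^-$ and $P_\ell^+$ be Poisson processes with rates $\lambda_\ell$ and $\lambda_\ell r_\ell^N$, respectively. All of these are independent. For $u\ge0$, set
\begin{align*}
X(-u)&=\gamma u+\sqrt{w_0}\,B^-(u)+\sum_\ell(\log r_\ell)P_\ell^-(u),\\
X(u)&=-(\gamma+w_0N)u+\sqrt{w_0}\,B^+(u)-\sum_\ell(\log r_\ell)P_\ell^+(u).
\end{align*}

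\item[Step II.] Set
\[
g(z)=
\begin{cases}
\exp\{X(z)-\varepsilon|z|\}&\text{in Model A},\\
\exp\{X(|z|)-(\bar a+\varepsilon)|z|\}&\text{in Model B},
\end{cases}
\]
and let $Z=\int_\R g(z)\,dz$.

\item[Step III.] Reweight the law of $X$ by $Z^N/E(Z^N)$. Let $\Pi$ be the resulting law of the density $f=g/Z$.
\end{description}

\begin{theorem}\label{thm:prior}
Assume that the scores have properties 1 and 2. Then $0<E(Z^N)<\infty$, so $\Pi$ is a proper prior on the densities of the model. Its marginal density is
\begin{equation}\label{marginal}
q(y):=\int\prod_{i=1}^N f(y_i)\,\Pi(df)
=\frac{1}{E(Z^N)}\exp\Big\{-D(y)-\varepsilon\sum_{i=1}^N|y_i|\Big\}.
\end{equation}
\end{theorem}

\noindent{\bf Proof}:
By \eqref{moment} and \eqref{kappa}, for $1\le j\le N-1$,
\[
\kappa(j+1)-2\kappa(j)+\kappa(j-1)
=w_0+\sum_\ell\lambda_\ell r_\ell^{j-1}(r_\ell-1)^2=a_{j+1}-a_j .
\]
Thus $\kappa(j)-\kappa(j-1)-a_j$ does not depend on $j$. Since $\kappa(0)=\kappa(N)=0$, we get
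\begin{equation}\label{scores}
\kappa(j)-\kappa(j-1)=a_j-\bar a,\qquad j=1,\ldots,N.
\end{equation}

The two halves of $X$ are independent, and each has stationary independent increments. The normal and Poisson moment generating functions give, for $u\ge0$,
\[
E\,e^{sX(-u)}=e^{u\kappa(s)},\qquad
E\,e^{sX(u)}=e^{u\{\kappa(N-s)-\kappa(N)\}}=e^{u\kappa(N-s)}.
\]
Fix $y\in\R^N$, and let $n(z)=\#\{i:y_i\le z\}$. Cut the line at $0,y_1,\ldots,y_N$, and express $\sum_iX(y_i)$ through the increments of $X$ over the resulting bounded intervals, each taken in the direction away from $0$. Consider an interval of length $b$ on which $n(z)=j$. Its increment is counted $j$ times if it lies to the left of $0$, and $N-j$ times if it lies to the right. In either case, it contributes the factor $e^{b\kappa(j)}$ to $E\prod_ie^{X(y_i)}$. Intervals with $j=0$ or $j=N$ contribute $1$. Therefore
\begin{align}
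E\prod_{i=1}^Ne^{X(y_i)}
&=\exp\Big\{\sum_{j=1}^{N-1}\kappa(j)\,(y_{(j+1)}-y_{(j)})\Big\}\nonumber\\
&=\exp\Big\{-\sum_{j=1}^N(a_j-\bar a)\,y_{(j)}\Big\},\label{identity}
\end{align}
where the second line uses summation by parts and \eqref{scores}.

Apply \eqref{identity} to $y$ in Model A, and to $(|y_1|,\ldots,|y_N|)$ in Model B. In both models,
\[
E\prod_ig(y_i)=\exp\Big\{-D(y)-\varepsilon\sum_i|y_i|\Big\}.
\]
Because $D\ge0$, integration over $y$ and Tonelli's theorem give $0<E(Z^N)\le(2/\varepsilon)^N$. In particular, $0<Z<\infty$ almost surely. The weight $Z^N$ in Step III cancels the normalizing constants in $\prod_if(y_i)$, which gives \eqref{marginal}. In Model B, $g$ is even, so $f$ is symmetric. \qed

\vspace{1ex}
We now present the main result.

\begin{theorem}\label{thm:test}
In either model, let $\varphi$ be the test \eqref{test}, with scores having properties 1 and 2, and let $\alpha$ be its size. Let $\psi$ be any test.

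(a) If $\beta_\psi(0,f)=\alpha$ and $\dot\beta_\psi(f)\ge\dot\beta_\varphi(f)$ for all $f\in\cF_0$, then $\psi=\varphi$ almost everywhere.

(b) If $\beta_\psi(0,f)\le\alpha$ and $\beta_\psi(\theta,f)\ge\beta_\varphi(\theta,f)$ for all $\theta>0$ and $f\in\cF_0$, then $\psi=\varphi$ almost everywhere. Hence $\varphi$ is admissible for testing $\theta=0$ against $\theta>0$ whenever $f$ ranges over a class of densities of the model that contains $\cF_0$.
\end{theorem}

\noindent{\bf Proof}:
(a) Outside a null set, $T$ takes finitely many values. We can increase $t$ slightly without changing $\varphi$, so we may assume that $|T-t|\ge d$ almost everywhere for some $d>0$. Choose $\varepsilon>0$ with $\varepsilon\sum_i|c_i|\le d/2$, and take $\Pi$ and $q$ from Theorem~\ref{thm:prior}. Let
\[
S(y)=T(y)+\varepsilon\sum_ic_i\sgn(y_i).
\]
By \eqref{grad} and \eqref{marginal}, we have $-c\cdot\nabla q=Sq$ almost everywhere. Put $h=\varphi-\psi$. Then $h\ge0$ where $T>t$, and $h\le0$ where $T<t$. Since $|S-T|\le d/2$,
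\begin{equation}\label{sign}
h\,(S-t)\ge\frac d2\,|h|\qquad\text{almost everywhere}.
\end{equation}

For $\sigma>0$, let $h_\sigma(x)=E\,h(x+\sigma\xi)$, where $\xi$ is standard normal in $\R^N$. Both $h_\sigma$ and $\nabla h_\sigma$ are bounded and continuous. If $f$ is the density of $G*N(0,\sigma^2)$, then
\[
\beta_\varphi(\theta,f)-\beta_\psi(\theta,f)=\int h_\sigma(x+\theta c)\,G^{\otimes N}(dx).
\]
The assumptions therefore give
\begin{equation}\label{mix}
\int h_\sigma\,dG^{\otimes N}=0,\qquad
\int c\cdot\nabla h_\sigma\,dG^{\otimes N}\le0
\end{equation}
for every finitely supported $G$, symmetric in Model B. Every distribution is a weak limit of finitely supported ones, which can be chosen symmetric if the limit is. Hence \eqref{mix} holds when $G$ has any density of the model.

Averaging \eqref{mix} over $\Pi$, we obtain
\[
\int h_\sigma\,q\,dy=0,\qquad\int(c\cdot\nabla h_\sigma)\,q\,dy\le0.
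\]
The function $q$ is locally Lipschitz, and both $q$ and $\nabla q$ decay exponentially. Integration by parts thus turns the second integral into $\int h_\sigma Sq\,dy$. Subtracting $t$ times the first gives
\[
\int h_\sigma\,(S-t)\,q\,dy\le0 .
\]
As $\sigma\to0$, $h_\sigma\to h$ almost everywhere, with $|h_\sigma|\le1$. Since $S$ is bounded, dominated convergence and \eqref{sign} yield $\int|h|\,q\,dy=0$. As $q>0$, we conclude that $h=0$ almost everywhere.

(b) For $f\in\cF_0$, letting $\theta\downarrow0$ shows that $\beta_\psi(0,f)\ge\alpha$. Hence $\beta_\psi(0,f)=\alpha$. The two power functions then agree at $0$, so their ordering for $\theta>0$ implies $\dot\beta_\psi(f)\ge\dot\beta_\varphi(f)$. Part (a) gives $\psi=\varphi$ almost everywhere. The two tests therefore have the same power under every distribution with a density. \qed

\vspace{1ex}
We next turn to estimation. Let $T_y(\theta)$ be minus the right derivative of the convex function $\theta\mapsto D(y-\theta c)$. It is a nonincreasing, right-continuous step function. For each fixed $\theta$, it equals $T(y-\theta c)$ for almost all $y$. Define
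\[
\hat\theta_t(y)=\sup\{\theta:T_y(\theta)>t\},
\]
where $t$ is such that this is finite. This is the lower confidence bound obtained by inverting \eqref{test}, and for $t=0$ it is a rank estimator of $\theta$. Following Birnbaum (1961), we compare estimators through the probabilities of errors of every size in each direction.

\begin{theorem}\label{thm:est}
In either model, assume properties 1 and 2. Suppose that an estimator $\delta(Y)$ satisfies
\begin{align*}
P_{\theta,f}(\delta>\theta+u)&\le P_{\theta,f}(\hat\theta_t>\theta+u),\\
P_{\theta,f}(\delta\le\theta-u)&\le P_{\theta,f}(\hat\theta_t\le\theta-u)
\end{align*}
for all $\theta\in\R$, $u>0$ and $f\in\cF_0$. Then $\delta=\hat\theta_t$ almost everywhere.
\end{theorem}

\noindent{\bf Proof}:
Fix $\theta_0$, and let $\psi(y)=\ind\{\delta(y+\theta_0c)>\theta_0\}$. The corresponding test based on $\hat\theta_t$ is $\ind\{T_y(0)>t\}$, which equals $\varphi(y)$ almost everywhere. The first inequality, with $\theta=\theta_0$ and $u\downarrow0$, gives $\beta_\psi(0,f)\le\alpha$. The second, with $\theta=\theta_0+u$, gives $\beta_\psi(u,f)\ge\beta_\varphi(u,f)$ for all $u>0$. By Theorem~\ref{thm:test}(b), the sets $\{\delta>\theta_0\}$ and $\{\hat\theta_t>\theta_0\}$ differ by a null set. Taking all rational $\theta_0$ completes the proof. \qed

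\begin{remark}
The competitors in Theorems~\ref{thm:test} and~\ref{thm:est} need not be invariant, equivariant or based on ranks. There is no conflict with asymptotic adaptation, because the density at which an adaptive test loses may change with $N$.
\end{remark}

\begin{remark}
The constant $\varepsilon$ serves only to make the prior proper. In Model A with nonconstant scores, $\kappa$ is strictly convex, so $\kappa'(0)<0<\kappa'(N)$. Both halves of $X$ then have negative mean, and the law of large numbers gives $Z<\infty$ almost surely even when $\varepsilon=0$. Weighting by $Z^N$ produces an improper prior whose marginal density is exactly $e^{-D}$. In any linear model, Jaeckel's estimator is therefore the maximizer of a marginal likelihood.
\end{remark}

\begin{remark}\label{rem:converse}
Up to taking limits, \eqref{moment} is also necessary for a representation of the form \eqref{marginal} in Model A. Suppose that \eqref{marginal} holds, up to a constant factor, for some prior and some centered scores. Put $s_j=a_1+\cdots+a_j$ and $s_0=0$. For $x>0$, let $U$ and $V$ be the averages of $f(z)e^{\varepsilon|z|}$ over $[0,\eta]$ and $[x,x+\eta]$. As $\eta\downarrow0$, we have $E(U^jV^{N-j})\to Ce^{xs_j}$, with $C>0$ independent of $j$. If the polynomial $\sum_{k=0}^{N-2}p_kr^k$ is nonnegative on $(0,\infty)$, then $(U-V)^2\sum_kp_kU^kV^{N-2-k}\ge0$. Hence
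\[
\sum_kp_k\big(e^{xs_{k+2}}-2e^{xs_{k+1}}+e^{xs_k}\big)\ge0.
\]
Dividing by $x$ and letting $x\downarrow0$ gives $\sum_kp_k(a_{k+2}-a_{k+1})\ge0$. By the separation theorem, the vector of increments lies in the closure of the convex cone defined by \eqref{moment}.
\end{remark}

\begin{remark}
Our results concern one-sided tests at their attainable levels, and errors that have a density. We make no claim for tests randomized on $\{T=t\}$, for singular error distributions, or for scores outside \eqref{moment}, such as those of the two-sample median test.
\end{remark}

\section{Scores of choice in rank tests}\label{sec:scores}

In this section, we show that the classical scores satisfy \eqref{moment} for every $N$.

\subsection{Scores generated by a function}

Let $J$ be an integrable function on $(0,1)$, and let $U_{(1)}<\cdots<U_{(N)}$ be uniform order statistics. The approximate and exact scores generated by $J$ are
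\[
a_j=J\Big(\frac{j}{N+1}\Big)\qquad\text{and}\qquad a_j=E\,J(U_{(j)}).
\]
We consider functions with
\begin{equation}\label{loewner}
J'(u)=b+\int_{\R\setminus(0,1)}\frac{\rho(dx)}{(x-u)^2}<\infty,\qquad0<u<1,
\end{equation}
for a constant $b\ge0$ and a nonnegative measure $\rho$. By Loewner's theorem, these are the operator monotone functions on $(0,1)$; see Donoghue (1974). We use only the formula \eqref{loewner}.

\begin{lemma}\label{lem:scores}
If $J$ is integrable and satisfies \eqref{loewner}, then its approximate and exact scores both satisfy \eqref{moment}.
\end{lemma}

\noindent{\bf Proof}:
With $\Delta=1/(N+1)$, the increments of the approximate and exact scores are, respectively,
\[
\int_0^\Delta J'(j\Delta+v)\,dv\qquad\text{and}\qquad
\binom Nj\int_0^1u^j(1-u)^{N-j}J'(u)\,du.
\]
The second formula holds because $P(U_{(j)}\le u<U_{(j+1)})=\binom Nju^j(1-u)^{N-j}$. Both increments are finite and linear in $J'$. By Tonelli's theorem, it suffices to write the contribution of each term of \eqref{loewner} as a nonnegative mixture of geometric sequences in $j$. The constant $b$ contributes $b\Delta$ in both cases, which corresponds to $r=1$.

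For the approximate scores, use
\[
(x-u)^{-2}=\int_0^\infty s\,e^{-s|x-u|}\,ds.
\]
At $u=j\Delta+v$, the integrand is geometric in $j$. Its ratio is $e^{s\Delta}$ if $x\ge1$, and $e^{-s\Delta}$ if $x\le0$.

For the exact scores, first let $x\ge1$. Let $U$ have the $\mathrm{Beta}(j+1,N-j+1)$ distribution, and let $V$ have the $\mathrm{Beta}(2,N)$ distribution. Write $(z)_k$ for the rising factorial. Expanding in powers of $1/x$, with all terms nonnegative, gives
\[
E(1-U/x)^{-2}=\sum_{k\ge0}\frac{(2)_k\,(j+1)_k}{(N+2)_k\,k!}\,x^{-k}=E(1-V/x)^{-j-1}.
\]
Consequently,
\[
\binom Nj\int_0^1\frac{u^j(1-u)^{N-j}}{(x-u)^2}\,du
=\frac{\Delta}{x^2}\,E(1-V/x)^{-j-1}.
\]
The law of $V$ does not depend on $j$, so the right side is a mixture of geometric sequences. The case $x\le0$ follows by replacing $(u,j,x)$ with $(1-u,N-j,1-x)$, which inverts the ratios. \qed

\subsection{Procedures satisfying the score condition}

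In Model A, the scores below are understood to be centered. This does not affect their increments.

\begin{example}
{\bf Wilcoxon scores}. Let $a_j=j$. Condition \eqref{moment} holds with a unit mass at $r=1$, and $\kappa(s)=s(s-N)/2$. The process is $X(z)=B(z)-N|z|/2$ for a two-sided Brownian motion $B$, and \eqref{identity} becomes
\[
E\prod_{i=1}^Ne^{X(y_i)}=\exp\Big\{-\frac12\sum_{i<k}|y_i-y_k|\Big\}.
\]
Theorem~\ref{thm:test} gives the admissibility of the rank-sum test and the signed-rank test. With $c_i=i$, it gives that of Spearman's test against a linear trend.

In the two-sample problem, the statistics $\hat\theta_t$ are the ordered differences between treated and control responses. In the one-sample problem, they are the ordered averages $(Y_i+Y_k)/2$, $i\le k$. Theorem~\ref{thm:est} applies to each of these confidence bounds. When the number of differences or averages is odd, $\hat\theta_0$ is the estimator of Hodges and Lehmann (1963). When it is even, the theorem applies to each of the two middle values. \qed
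\end{example}

\begin{example}
{\bf Log-rank scores}. Let $a_j=\sum_{k=1}^j(N-k+1)^{-1}$. Then
\[
a_{j+1}-a_j=\frac1{N-j}=\int_1^\infty r^j\,r^{-N-1}\,dr,
\]
so \eqref{moment} holds. Apply Model A to the logarithms of uncensored lifetimes. The Savage, or log-rank, test is then admissible against changes of time scale with an unknown baseline density. \qed
\end{example}

\begin{example}
{\bf Normal scores}. Let $\Phi$ be the standard normal distribution function. The Appendix shows that $J=\Phi^{-1}$ satisfies \eqref{loewner}. By Lemma~\ref{lem:scores}, our theorems apply to the Fisher--Yates test, which uses the exact scores, and to the van der Waerden test, which uses the approximate scores.

The signed-rank versions use the nonnegative function $J_+(u)=\Phi^{-1}\{(1+u)/2\}$. If $(b,\rho)$ represents $\Phi^{-1}$ in \eqref{loewner}, then
\[
J_+'(u)=\frac b2+\int\frac{2\,\rho(dx)}{(2x-1-u)^2}.
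\]
Since $2x-1\notin(0,1)$ whenever $x\notin(0,1)$, this again has the form \eqref{loewner}. The signed normal scores tests are therefore admissible in Model B. \qed
\end{example}

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Beran, R. (1974). Asymptotically efficient adaptive rank estimates in location models. \emph{Ann. Statist.} 2, 63--74.
\item Birnbaum, A. (1961). A unified theory of estimation, I. \emph{Ann. Math. Statist.} 32, 112--135.
\item Chernoff, H. and I. R. Savage (1958). Asymptotic normality and efficiency of certain nonparametric test statistics. \emph{Ann. Math. Statist.} 29, 972--994.
\item Diaconis, P. and D. Freedman (1986). On inconsistent Bayes estimates of location. \emph{Ann. Statist.} 14, 68--87.
\item Doksum, K. (1974). Tailfree and neutral random probabilities and their posterior distributions. \emph{Ann. Probab.} 2, 183--201.
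\item Donoghue, W. F. (1974). \emph{Monotone Matrix Functions and Analytic Continuation}. Springer.
\item Ferguson, T. S. (1973). A Bayesian analysis of some nonparametric problems. \emph{Ann. Statist.} 1, 209--230.
\item H\'ajek, J. (1962). Asymptotically most powerful rank-order tests. \emph{Ann. Math. Statist.} 33, 1124--1147.
\item H\'ajek, J. and Z. \v{S}id\'ak (1967). \emph{Theory of Rank Tests}. Academic Press.
\item Hodges, J. L. and E. L. Lehmann (1956). The efficiency of some nonparametric competitors of the $t$-test. \emph{Ann. Math. Statist.} 27, 324--335.
\item Hodges, J. L. and E. L. Lehmann (1963). Estimates of location based on rank tests. \emph{Ann. Math. Statist.} 34, 598--611.
\item Jaeckel, L. A. (1972). Estimating regression coefficients by minimizing the dispersion of the residuals. \emph{Ann. Math. Statist.} 43, 1449--1458.
\item Kardar, M. (1987). Replica Bethe ansatz studies of two-dimensional interfaces with quenched random impurities. \emph{Nuclear Phys. B} 290, 582--602.
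\item Lehmann, E. L. (2009). Parametric versus nonparametrics: two alternative methodologies. \emph{J. Nonparametr. Stat.} 21, 397--405.
\item Lehmann, E. L. and J. P. Romano (2005). \emph{Testing Statistical Hypotheses} (3rd ed.). Springer.
\item Lehmann, E. L. and C. Stein (1949). On the theory of some non-parametric hypotheses. \emph{Ann. Math. Statist.} 20, 28--45.
\item Lenk, P. J. (1988). The logistic normal distribution for Bayesian, nonparametric, predictive densities. \emph{J. Amer. Statist. Assoc.} 83, 509--516.
\item Leonard, T. (1978). Density estimation, stochastic processes and prior information. \emph{J. Roy. Statist. Soc. B} 40, 113--146.
\item Olver, F. W. J., D. W. Lozier, R. F. Boisvert, and C. W. Clark (Eds.) (2010). \emph{NIST Handbook of Mathematical Functions}. Cambridge University Press.
\item Parisi, G. (1990). On the replica approach to random directed polymers in two dimensions. \emph{J. Phys. France} 51, 1595--1606.
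\item Stein, C. (1956). Efficient nonparametric testing and estimation. \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.} 1, 187--195.
\item Stone, C. J. (1975). Adaptive maximum likelihood estimators of a location parameter. \emph{Ann. Statist.} 3, 267--284.
\end{list}
}

\section*{Appendix: The normal quantile function}

We prove that $\Phi^{-1}$ satisfies \eqref{loewner}. We use the Nevanlinna representation in the following form (Donoghue, 1974, Chapter II). Suppose that $Q$ is analytic on
\[
\Omega=\mathbb C\setminus\{(-\infty,0]\cup[1,\infty)\},
\]
is real on $(0,1)$, and has nonnegative imaginary part in the upper half-plane. Then
\begin{equation}\label{nev}
Q(w)=a+bw+\int_{\R\setminus(0,1)}\Big(\frac1{x-w}-\frac{x}{1+x^2}\Big)\rho(dx),
\end{equation}
where $a$ is real, $b\ge0$, and $\rho$ is a nonnegative measure with $\int(1+x^2)^{-1}\rho(dx)<\infty$. Differentiating \eqref{nev} gives \eqref{loewner}. It is therefore enough to extend $\Phi^{-1}$ to such a function $Q$.

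The function $\Phi$ is entire, and $\Phi'(z)=(2\pi)^{-1/2}e^{-z^2/2}$ never vanishes. Thus $\Phi$ is locally invertible everywhere. The expansion of the complementary error function (Olver et al., 2010, formula 7.12.1) gives
\[
1-\Phi(z)=\frac{\Phi'(z)}{z}\{1+o(1)\}
\]
as $|z|\to\infty$, uniformly for $\operatorname{Re}z\ge0$. Together with $\Phi(-z)=1-\Phi(z)$, this shows that, for all sufficiently large $|z|$,
\begin{equation}\label{lower}
|\Phi'(z)|\ge\tfrac12|z|\min\{|\Phi(z)|,|1-\Phi(z)|\}.
\end{equation}

Let $w(s)$, $0\le s\le1$, be a piecewise smooth path in $\Omega$ starting at $1/2$. Continue the inverse branch along this path from $z(0)=0$. As long as the continuation exists,
\[
\Phi(z(s))=w(s),\qquad z'(s)=\frac{w'(s)}{\Phi'(z(s))}.
\]
The path stays a positive distance from $0$ and $1$. Hence \eqref{lower} bounds $|\Phi'(z(s))|$ away from zero when $|z(s)|$ is large. On bounded sets, $|\Phi'|$ is bounded away from zero by continuity. It follows that $z'(s)$ is bounded. At the end of any interval of existence, $z(s)$ therefore has a finite limit, and local invertibility extends the branch further. Thus the branch continues along the whole path.

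Since $\Omega$ is simply connected, the monodromy theorem gives an analytic function $Q$ on $\Omega$ with $\Phi(Q(w))=w$ and $Q=\Phi^{-1}$ on $(0,1)$. If $Q(w)$ is real, then so is $w=\Phi(Q(w))$. Hence $\operatorname{Im}Q$ has no zero in the upper half-plane, and its sign there is constant. This sign is positive because $Q'(1/2)=\sqrt{2\pi}>0$. The representation \eqref{nev} applies, which completes the proof.

\end{document}
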